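\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\ch{\textsf{\textup{CH}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\s{\subseteq}
\newcommand\sq{\sqsubseteq}
\newcommand\br{\blacktriangleright}
\newcommand\cat{{}^\smallfrown}
\newcommand\A{\mathbb A}
\newcommand\M{\mathbb M}
\newcommand\Q{\mathbb Q}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\otp}{otp}
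\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Add}{Add}

\begin{document}
\title[Colorings and thin-tall spaces]{Strongly unbounded colorings and \\ thin-tall spaces of uncountable width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally compact scattered space is $\lambda$-thin-tall if it has $\lambda^+$
Cantor--Bendixson levels, each of size $\lambda$. For $\lambda=\omega$, such spaces
were built in $\zfc$ in the 1970s. For regular uncountable $\lambda$ they were later
obtained from morasses, and it remained open whether $\zfc$ provides one for
$\lambda=\omega_1$.

We show that it does not: the nonexistence of an $\omega_1$-thin-tall space is
equiconsistent with an inaccessible cardinal. We also show that the continuum
hypothesis does provide one. More generally, we use subadditive colorings to
build a $\lambda$-thin-tall space whenever $\lambda^{<\lambda}=\lambda$, and whenever
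$\lambda$ is a singular strong limit cardinal at which $\square_\lambda$ holds.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem about scattered spaces is to determine how many Cantor--Bendixson
levels a space can have when all of its levels are small. Throughout, \emph{LCS}
abbreviates ``locally compact, scattered and Hausdorff''.

\begin{defn}
For an infinite cardinal $\lambda$, an LCS space is \emph{$\lambda$-thin-tall} if its
height is $\lambda^+$ and each of its $\lambda^+$ levels has size $\lambda$.
\end{defn}

By Stone duality, one may equally speak of superatomic Boolean algebras of width
$\lambda$ and height $\lambda^+$. Rajagopalan \cite{Ra} and Juh\'asz and Weiss
\cite{JW} constructed $\omega$-thin-tall spaces in $\zfc$. Whether the same can be
done at $\omega_1$ is a long-standing question; see the surveys \cite{Ba,Ma}. The
closest earlier results are the following.
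\begin{itemize}
\item Koepke and Mart\'inez \cite{KM} obtained a $\lambda$-thin-tall space, for regular
  $\lambda$, from a simplified $(\lambda,1)$-morass. Such morasses exist in
  $\mathrm L$, but their existence does not follow from $\gch$.
\item Juh\'asz, Shelah, Soukup and Szentmikl\'ossy \cite{JSSS} showed that, if
  $\lambda^{<\lambda}=\lambda$, then some LCS space of height $\lambda^+$ has only
  $\lambda$ isolated points. They deduced in $\zfc$ that some LCS space of height
  $\omega_2$ has only $\omega_1$ isolated points. These results bound the bottom
  level only.
\item Just \cite{Ju} showed that in the Cohen model there is no LCS space of width
  $\omega$ and height $\omega_2$.
\item Baumgartner and Shelah \cite{BS} showed that in Mitchell's model there is no LCS
  space whose first $\omega_1$ levels have size at most $\omega_1$ and whose next
  level has size $\omega_2$.
\end{itemize}

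In this paper we answer the question. The colorings we use are related to the work of Lambie-Hanson
and Rinot \cite{LHR} on strongly unbounded colorings. In their notation, a coloring
$c:[\kappa]^2\rightarrow\theta$ witnesses $\U(\kappa,\kappa,\theta,2)$ if, for each
$i<\theta$, every set in $[\kappa]^\kappa$ has a subset of size $\kappa$ on whose pairs
$c$ exceeds $i$. Thus each single color is exceeded on large sets, although no pair
exceeds all colors. Lambie-Hanson and Rinot obtain such colorings, and stronger ones,
from walks on ordinals. They turn this contrast into a poset whose short powers are
$\kappa$-Knaster and whose $\theta^{\text{th}}$ power is not $\kappa$-cc.

A similar contrast appears when we fit $\lambda^+$ well-founded trees of increasing rank
into a set of size $\lambda$. At each color $i$, the ordinals below $\lambda^+$ will
fall into only $\lambda$ classes, and the classes will label the edges of the trees.
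Two ordinals $\beta\ne\gamma$ will share a class only at colors below
$c(\beta,\gamma)$. The colorings of \cite{LHR} are closed. To control how our trees
overlap, we need subadditive ones instead (see \cite{To,LHR3}).

\begin{defn}\label{narrow}
Let $\theta\le\lambda$ be infinite cardinals, and let
$c:[\lambda^+]^2\rightarrow\theta$. For $\beta<\lambda^+$ and $i<\theta$, put
$$D_i(\beta):=\{\alpha<\beta\mid c(\alpha,\beta)\le i\}\cup\{\beta\},$$
and let $\tp_i(\beta)$ be the isomorphism type of the colored well-order
$(D_i(\beta),<,c)$. Here isomorphisms must preserve the value of $c$.
\begin{enumerate}
\item $c$ is \emph{subadditive} if, whenever $\alpha<\beta<\gamma<\lambda^+$,
  $$c(\alpha,\gamma)\le\max\{c(\alpha,\beta),c(\beta,\gamma)\}\quad\text{and}\quad
    c(\alpha,\beta)\le\max\{c(\alpha,\gamma),c(\beta,\gamma)\}.$$
\item $c$ is \emph{narrow} if
  $|\{\tp_i(\beta)\mid i<\theta,\ \beta<\lambda^+\}|\le\lambda$.
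\end{enumerate}
\end{defn}

\subsection{Summary of results}

We begin with the existence theorem.

\begin{thma}
Let $\lambda$ be an infinite cardinal. If $\lambda^+$ carries a narrow subadditive
coloring, then there is a $\lambda$-thin-tall space. In particular, there is such a
space in each of the following cases:
\begin{enumerate}
\item $\lambda^{<\lambda}=\lambda$;
\item $\lambda$ is a singular strong limit cardinal and $\square_\lambda$ holds.
\end{enumerate}
\end{thma}
\begin{proof}
See Theorem~\ref{construction} and Corollary~\ref{existence}.
\end{proof}

So $\ch$ yields an $\omega_1$-thin-tall space, $\gch$ yields a $\lambda$-thin-tall space
for every regular $\lambda$, and in $\mathrm L$ there is one for every infinite
$\lambda$. To the best of our knowledge, no example with singular $\lambda$ was known
to be consistent.

The next theorem shows that the hypothesis in Clause~(1) cannot be dropped.

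\begin{thmb}
Let $\lambda$ be regular and uncountable, and let $\kappa>\lambda$ be inaccessible.
There is a forcing extension that preserves all cardinals $\le\lambda$, satisfies
$2^{\aleph_0}=\lambda^+=\kappa$, and in which every LCS space with all levels of size
at most $\lambda$ has size at most $\lambda$.
\end{thmb}
\begin{proof}
See Fact~\ref{mitchell} and Theorem~\ref{nonexistence}.
\end{proof}

\begin{thmc}
The statement ``there is no $\omega_1$-thin-tall space'' is equiconsistent, over
$\zfc$, with the existence of an inaccessible cardinal.
\end{thmc}
\begin{proof}
See Corollary~\ref{equi}.
\end{proof}

\subsection{Structure of the paper}

Section~\ref{prelim} collects what we need about scattered spaces and colorings.
In Section~\ref{spaces}, we derive a family of trees from a coloring and prove
Theorem~A. Section~\ref{model} is devoted to Theorems B and C. The proof of Theorem~B
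is an analysis of Mitchell's forcing \cite{Mi} and makes no use of colorings. Some
questions are listed in Section~\ref{remarks}.

\subsection{Notation and conventions}

The $\alpha^{\text{th}}$ Cantor--Bendixson level of a scattered space $X$ is
$I_\alpha(X)$, and $\rk(x)=\alpha$ means that $x\in I_\alpha(X)$. The \emph{height} of
$X$ is the least $\alpha$ with $I_\alpha(X)=\emptyset$. A set $U$ \emph{splits} a set
$y$ if both $y\cap U$ and $y\setminus U$ are infinite. For finite sequences,
$\sigma\sq\tau$ means that $\sigma$ is an initial segment of $\tau$. We regard
colorings as symmetric functions. In forcing, stronger conditions are smaller.

\section{Preliminary results}\label{prelim}

\subsection{Scattered spaces}

The following facts are standard. The last one holds because the one-point
compactification of an LCS space is scattered, and hence sequentially compact.

\begin{fact}\label{lcs}
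Let $X$ be an LCS space.
\begin{enumerate}
\item Every $x\in X$ has arbitrarily small compact open neighborhoods in which all
  other points have rank less than $\rk(x)$.
\item Every neighborhood of $x$ meets $I_\alpha(X)$ for all $\alpha\le\rk(x)$. In
  particular, a compact open set $K$ is the closure of $K\cap I_0(X)$.
\item The ranks of the points of a nonempty compact set $K$ have a maximum, denoted
  by $\rk(K)$, and only finitely many points of $K$ attain it.
\item An infinite open set $Y\s X$ has at most $|Y|$ compact open subsets.
\item Every infinite subset of $X$ has an infinite subset that is split by no compact
  open set.
\end{enumerate}
\end{fact}

We shall produce LCS spaces by a known device (cf.~\cite{BR,JSSS}).

\begin{lemma}\label{stone}
Let $\mathcal F$ be a family of subsets of some set. Suppose that $\mathcal F$ is
closed under binary intersections and has no infinite strictly decreasing sequence.
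Let $\mathcal B$ be the Boolean algebra generated by $\mathcal F$. Then the set $X$ of
ultrafilters on $\mathcal B$ that meet $\mathcal F$ is an open, scattered subspace of
the Stone space of $\mathcal B$.
\end{lemma}
\begin{proof}
Clearly $X$ is open. For $u\in X$, the family $u\cap\mathcal F$ has a least element
$F_u$. Then $u\cap\mathcal F=\{F\in\mathcal F\mid F_u\s F\}$, so $F_u$ determines $u$.
Given a nonempty $Y\s X$, choose $u\in Y$ with $F_u$ minimal. If $v\in Y$ and
$F_u\in v$, then $F_v\s F_u$, so $F_v=F_u$ and $v=u$. Thus $u$ is isolated in $Y$.
\end{proof}

A quasi-order $\preceq$ is a \emph{well-quasi-order} if every sequence
$\langle x_n\mid n<\omega\rangle$ has $k<n$ with $x_k\preceq x_n$. The product of two
well-quasi-orders is again one, and a well-quasi-order has no infinite strictly
decreasing sequence of downward closed sets. We need one special case of Higman's
theorem.

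\begin{fact}[Higman, \cite{Hi}]\label{higman}
For finite sets $a,b$ of pairs of ordinals, write $a\preceq b$ if for each
$(i,\alpha)\in a$ there is $(j,\beta)\in b$ with $i\le j$ and $\alpha\le\beta$. Then
$\preceq$ is a well-quasi-order.
\end{fact}

\subsection{Narrow colorings}

\begin{lemma}\label{types}
Let $c:[\lambda^+]^2\rightarrow\theta$ be subadditive, let $\beta,\gamma<\lambda^+$, and
let $i<\theta$.
\begin{enumerate}
\item If $\alpha\in D_i(\beta)$, then $D_i(\alpha)=D_i(\beta)\cap(\alpha+1)$.
\item Suppose that $\tp_i(\beta)=\tp_i(\gamma)$, and let
  $\pi:D_i(\beta)\rightarrow D_i(\gamma)$ be the order isomorphism. For all
  $\alpha\in D_i(\beta)$ and $j\le i$, we have $\pi[D_j(\alpha)]=D_j(\pi(\alpha))$, and
  hence $\tp_j(\alpha)=\tp_j(\pi(\alpha))$.
\item If $\tp_i(\beta)=\tp_i(\gamma)$ and $\beta\neq\gamma$, then $c(\beta,\gamma)>i$.
\end{enumerate}
\end{lemma}
\begin{proof}
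(1) The two inclusions follow from the two inequalities in
Definition~\ref{narrow}(1).

(2) By (1), $D_j(\alpha)\s D_i(\beta)$ and $D_j(\pi(\alpha))\s D_i(\gamma)$. Now use the
fact that $\pi$ preserves both $<$ and $c$.

(3) If $\beta<\gamma$ and $c(\beta,\gamma)\le i$, then $D_i(\beta)$ is a proper initial
segment of $D_i(\gamma)$ by (1). So the two sets have different order types.
\end{proof}

\begin{remark}
By Clause~(3), if $c$ is narrow and subadditive, then for each $i<\theta$ the cardinal
$\lambda^+$ is the union of $\lambda$ sets on whose pairs $c$ exceeds $i$. So $c$
witnesses a strong form of $\U(\lambda^+,\lambda^+,\theta,2)$.
\end{remark}

Walks on ordinals supply the colorings that we need.

\begin{fact}[Todorcevic, {\cite[Chapters 7 and 9]{To}}]\label{rho}
Let $\lambda$ be an infinite cardinal. If $\lambda$ is regular, or if $\square_\lambda$
holds, then there is a subadditive $c:[\lambda^+]^2\rightarrow\lambda$ such that
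$|D_i(\beta)|<\lambda$ for all $i<\lambda$ and $\beta<\lambda^+$.
\end{fact}

\begin{cor}\label{getnarrow}
Suppose that $2^{<\lambda}=\lambda$, and that $\lambda$ is regular or $\square_\lambda$
holds. Then $\lambda^+$ carries a narrow subadditive coloring.
\end{cor}
\begin{proof}
Take $c$ as in Fact~\ref{rho}. By Lemma~\ref{types}(1), $c$ is at most $i$ on pairs from
$D_i(\beta)$. So every type is represented by a map from $[\varepsilon]^2$ to $i+1$, for
some $\varepsilon,i<\lambda$. There are at most $2^{<\lambda}$ such maps.
\end{proof}

\section{Spaces from colorings}\label{spaces}

Until Corollary~\ref{existence}, we fix infinite cardinals $\theta\le\lambda$ and a
narrow subadditive coloring $c:[\lambda^+]^2\rightarrow\theta$.

\subsection{Descents}

For $\alpha<\beta<\lambda^+$ and $c(\alpha,\beta)\le i<\theta$, define the \emph{label}
$$\ell(\beta,i,\alpha):=\bigl(i,\ \tp_i(\beta),\ \otp(D_i(\beta)\cap\alpha)\bigr).$$
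We call $i$ the \emph{color} of this label. Let $\Lambda$ be the set of all labels.
Since $c$ is narrow, $|\Lambda|\le\lambda$.

\begin{defn}
A \emph{descent from $\beta$} is a finite sequence
$q=\langle\beta_0,i_0,\beta_1,\ldots,i_{n-1},\beta_n\rangle$, possibly with $n=0$, such
that $\beta_0=\beta$ and, for all $k<n$, we have $i_k<\theta$ and
$\beta_{k+1}\in D_{i_k}(\beta_k)\cap\beta_k$. Write $m_k:=\max\{i_0,\ldots,i_k\}$.
\begin{itemize}
\item The \emph{code} of $q$ is $\langle\ell(\beta_k,i_k,\beta_{k+1})\mid k<n\rangle$.
\item The \emph{profile} of $q$ is $\pr(q):=\{(m_k,\beta_k)\mid k<n\}$.
\end{itemize}
\end{defn}

A descent is determined by its first ordinal together with its code. By
Lemma~\ref{types}(1) and induction on $k<n$,
\begin{equation}\label{inside}
\beta_k,\beta_{k+1}\in D_{m_k}(\beta)\quad\text{and}\quad
D_{m_k}(\beta_k)=D_{m_k}(\beta)\cap(\beta_k+1).
\end{equation}

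A \emph{generator} is a pair $g=(\sigma,\beta)$ with $\sigma\in{}^{<\omega}\Lambda$ and
$\beta<\lambda^+$. For such a pair, let
$$T(g):=\{\sigma\cat\tau\mid \tau\text{ is the code of a descent from }\beta\},$$
and let $e_g:T(g)\rightarrow\lambda^+$ send $\sigma\cat\tau$ to the last ordinal of that
descent. If $\tau\in T(g)$ and $\sigma\sq\upsilon\sq\tau$, then $\upsilon\in T(g)$.
Moreover, for every $\upsilon\in T(g)$,
\begin{equation}\label{cone}
\{\tau\in T(g)\mid\upsilon\sq\tau\}=T(\upsilon,e_g(\upsilon)),
\end{equation}
and the maps $e_g$ and $e_{(\upsilon,e_g(\upsilon))}$ agree on this set.

The next lemma is the heart of the construction. It shows that the overlap of two of
these trees is governed by profiles alone.

\begin{lemma}\label{copy}
Let $q=\langle\beta_0,i_0,\ldots,\beta_n\rangle$ and
$q'=\langle\gamma_0,i_0,\ldots,\gamma_n\rangle$ be descents from $\beta$ and $\gamma$,
respectively, with the same code and with $n>0$. There is a function $\pi$ such that:
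\begin{enumerate}
\item for all $k<n$, $\tp_{m_k}(\beta_k)=\tp_{m_k}(\gamma_k)$, and $\pi$ extends the
  order isomorphism $\pi_k:D_{m_k}(\beta_k)\rightarrow D_{m_k}(\gamma_k)$;
\item if $p=\langle\alpha_0,j_0,\ldots,\alpha_s\rangle$ is a descent from $\beta$ with
  $\pr(p)\preceq\pr(q)$, then $\langle\pi(\alpha_0),j_0,\ldots,\pi(\alpha_s)\rangle$ is a
  descent from $\gamma$ with the same code as $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We show by induction on $k<n$ that $\tp_{m_k}(\beta_k)=\tp_{m_k}(\gamma_k)$ and
$\pi_k(\beta_{k+1})=\gamma_{k+1}$. If $m_k=i_k$, the types are equal because the labels
are. Otherwise $k>0$ and $m_k=m_{k-1}$. Then $\pi_{k-1}(\beta_k)=\gamma_k$, so the types
are equal by Lemma~\ref{types}(2). In both cases, $\pi_k$ maps $D_{i_k}(\beta_k)$ onto
$D_{i_k}(\gamma_k)$. As $\beta_{k+1}$ and $\gamma_{k+1}$ occupy the same position in
these sets, $\pi_k(\beta_{k+1})=\gamma_{k+1}$.

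If $k+1<n$, then by Lemma~\ref{types}(2) both $\pi_k$ and $\pi_{k+1}$ map
$D_{m_k}(\beta_{k+1})$ onto $D_{m_k}(\gamma_{k+1})$. Being order-preserving, they agree
on this set. Now let $k<l<n$. By \eqref{inside},
$$\dom(\pi_k)\cap\dom(\pi_l)=D_{m_k}(\beta)\cap(\beta_l+1),$$
and this set is contained in $D_{m_r}(\beta_{r+1})$ whenever $k\le r<l$. So $\pi_k$ and
$\pi_l$ agree on it. Hence $\pi:=\bigcup_{k<n}\pi_k$ is a function.

(2) We have $\pi(\alpha_0)=\pi(\beta)=\gamma$. Fix $r<s$, and choose $k<n$ with
$\max\{j_0,\ldots,j_r\}\le m_k$ and $\alpha_r\le\beta_k$. By \eqref{inside}, applied to
both $p$ and $q$,
$$\alpha_r\in D_{m_k}(\beta)\cap(\beta_k+1)=\dom(\pi_k).$$
By Lemma~\ref{types}(2), $\pi$ maps $D_{j_r}(\alpha_r)$ isomorphically onto
$D_{j_r}(\pi(\alpha_r))$. So $\ell(\pi(\alpha_r),j_r,\pi(\alpha_{r+1}))$ is defined and
equals $\ell(\alpha_r,j_r,\alpha_{r+1})$.
\end{proof}

By Lemma~\ref{types}(3), two distinct ordinals share no label of large color. We need
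one bound that works along the whole overlap of two trees.

\begin{lemma}\label{threshold}
For all generators $g,g'$ there is $i<\theta$ with the following property. If
$\upsilon\cat\langle\ell\rangle\in T(g)\cap T(g')$ and the color of $\ell$ exceeds $i$,
then $\upsilon\in T(g)\cap T(g')$ and $e_g(\upsilon)=e_{g'}(\upsilon)$.
\end{lemma}
\begin{proof}
Write $g=(\sigma,\beta)$ and $g'=(\sigma',\gamma)$. If $i$ bounds the colors that occur
in $\sigma$ and $\sigma'$, then the first conclusion holds. For the second, we may
assume that $T(g)\cap T(g')\ne\emptyset$ and, by symmetry, that $\sigma\sq\sigma'$. Then
$\sigma'\in T(g)$, so by \eqref{cone} we may assume that $\sigma=\sigma'$. Deleting this
common prefix, we may assume that it is empty.

Suppose that no $i$ works. Recursively choose, for $n<\omega$, descents $q_n$ from
$\beta$ and $q_n'$ from $\gamma$ with the same nonempty code, such that:
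\begin{itemize}
\item their penultimate ordinals, $\xi_n$ and $\xi'_n$, are distinct;
\item their last color exceeds $c(\xi_k,\xi'_k)$ for all $k<n$.
\end{itemize}
By Fact~\ref{higman}, there are $k<n$ with $\pr(q_k)\preceq\pr(q_n)$ and
$\xi_k\le\xi_n$. Let $\pi$ be given by Lemma~\ref{copy} for $q_n$ and $q'_n$, and let $m$
be the largest color in $q_n$. By Lemma~\ref{copy}(2), $\pi$ carries $q_k$ to $q_k'$, so
$\pi(\xi_k)=\xi'_k$. All colors in $q_k$ are at most $m$, so \eqref{inside} gives
$$\xi_k\in D_m(\beta)\cap(\xi_n+1)=D_m(\xi_n).$$
By Lemmas \ref{copy}(1) and \ref{types}(2), $\tp_m(\xi_k)=\tp_m(\xi_k')$. Since
$m>c(\xi_k,\xi'_k)$, this contradicts Lemma~\ref{types}(3).
\end{proof}

\subsection{The construction}

\begin{thm}\label{construction}
If $\lambda^+$ carries a narrow subadditive coloring, then there is a
$\lambda$-thin-tall space.
\end{thm}
\begin{proof}
Let $\mathcal F$ consist of all sets $T(g_0)\cap\cdots\cap T(g_n)$, where
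$g_0,\ldots,g_n$ are generators.

\begin{claim}
$\mathcal F$ has no infinite strictly decreasing sequence.
\end{claim}
\begin{proof}
Suppose that $\langle F_n\mid n<\omega\rangle$ is such a sequence. Each $F_n$ is
nonempty, so by \eqref{cone} it has the form $\bigcap_{\gamma\in a_n}T(\sigma_n,\gamma)$,
where $\sigma_n$ is its shortest element and $a_n$ is finite and nonempty. The
sequences $\sigma_n$ form a $\sq$-chain inside a single set $T(g)$, and $e_g$ strictly
decreases along proper extensions. So, after discarding finitely many terms, we may
assume that all $\sigma_n$ equal one sequence $\sigma$.

Fix $\beta\in a_0$, and identify $T(\sigma,\beta)$ with the set of descents from $\beta$.
Compare descents by applying $\preceq$ to their profiles. By Fact~\ref{higman}, this
is a well-quasi-order. By Lemma~\ref{copy}(2), $T(\sigma,\beta)\cap T(\sigma,\gamma)$ is
downward closed for every $\gamma$. So every $F_n$ is a downward closed subset of
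$T(\sigma,\beta)$, which is impossible.
\end{proof}

Let $\mathcal B$ and $X$ be as in Lemma~\ref{stone}, so that $X$ is an LCS space. Let
$\mathcal R$ consist of the nonempty $W\in\mathcal B$ that are covered by finitely many
sets $T(g)$. The nonempty compact open subsets of $X$ are exactly the sets
$[W]:=\{u\in X\mid W\in u\}$ with $W\in\mathcal R$. We write $\rk(W)$ for $\rk([W])$.

For a generator $(\sigma,\beta)$ and $i<\theta$, let $T^{>i}(\sigma,\beta)$ consist of
the members of $T(\sigma,\beta)$ that extend $\sigma\cat\langle\ell\rangle$ for some label
$\ell$ of color greater than $i$.

\begin{claim}\label{tall}
If $W\in\mathcal R$ and $T^{>i}(\sigma,\beta)\s W$, then $\rk(W)\ge\beta$.
\end{claim}
\begin{proof}
We argue by induction on $\beta$. Let $\alpha<\beta$. For every $j<\theta$ above both $i$
and $c(\alpha,\beta)$, the set $W$ contains
$T(\sigma\cat\langle\ell(\beta,j,\alpha)\rangle,\alpha)$. These infinitely many sets are
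pairwise disjoint, and each has rank at least $\alpha$ by the induction hypothesis. By
Fact~\ref{lcs}(3), $\rk(W)>\alpha$.
\end{proof}

In particular, the height of $X$ is at least $\lambda^+$. It remains to bound the
levels.

\begin{claim}\label{thin}
For every $\alpha<\lambda^+$, at most $\lambda$ sets $W\in\mathcal R$ satisfy
$\rk(W)\le\alpha$.
\end{claim}
\begin{proof}
Given such a $W$, choose generators $g_k=(\sigma_k,\beta_k)$, for $k<n$, and a family
$\mathcal S$ of nonempty subsets of $n$, such that
$$W=\{\tau\mid a(\tau)\in\mathcal S\},\quad\text{where}\quad
a(\tau):=\{k<n\mid\tau\in T(g_k)\}.$$
Then choose $i<\theta$ so large that:
\begin{itemize}
\item $i$ bounds the colors that occur in the sequences $\sigma_k$;
\item $i$ is as in Lemma~\ref{threshold} for every pair $g_k,g_l$;
\item $c(\alpha,\beta_k)\le i$ whenever $\alpha<\beta_k$.
\end{itemize}
Define the \emph{signature} of $W$ to be
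$$\bigl(\mathcal S,\ i,\
\langle(\sigma_k,\tp_i(\beta_k),\min\{\alpha,\beta_k\})\mid k<n\rangle\bigr).$$
There are at most $\lambda$ signatures, so it is enough to prove that the signature
determines $W$.

Call a sequence of labels \emph{low} if all of its colors are at most $i$. For a low
$\upsilon$ and an ordinal $\xi$, put
$$b(\upsilon,\xi):=\{k<n\mid\upsilon\in T(g_k)\text{ and }e_{g_k}(\upsilon)=\xi\}.$$
We first check that
\begin{equation}\label{pattern}
\text{if }b(\upsilon,\xi)\ne\emptyset\text{ and }\tau\in T^{>i}(\upsilon,\xi),
\text{ then }a(\tau)=b(\upsilon,\xi).
\end{equation}
The inclusion $b(\upsilon,\xi)\s a(\tau)$ follows from \eqref{cone}. Conversely, let
$l\in a(\tau)$, fix $k\in b(\upsilon,\xi)$, and let $\ell$ be the label that follows
$\upsilon$ in $\tau$. Since $\sigma_l$ is a low initial segment of $\tau$, we have
$\sigma_l\sq\upsilon$. So $\upsilon\cat\langle\ell\rangle\in T(g_k)\cap T(g_l)$, and the
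choice of $i$ gives $l\in b(\upsilon,\xi)$.

Now let $W'\in\mathcal R$ have rank at most $\alpha$ and the same signature as $W$. We
use primes for the objects attached to $W'$. For $k<n$, let
$\pi_k:D_i(\beta_k)\rightarrow D_i(\beta'_k)$ be the order isomorphism. By
Lemma~\ref{types}(2), $\pi_k$ and its inverse preserve descents with low codes, and
they preserve the codes. So $T(g_k)$ and $T(g_k')$ have the same low members, and
$e_{g'_k}(\upsilon)=\pi_k(e_{g_k}(\upsilon))$ for each low member $\upsilon$. By
Lemma~\ref{types}(1) and the choice of $i$,
$$D_i(\beta_k)\cap(\alpha+1)=D_i(\min\{\alpha,\beta_k\})=D_i(\beta'_k)\cap(\alpha+1),$$
and $\pi_k$ is the identity on this common initial segment. It follows that, for every
low $\upsilon$ and every $\xi\le\alpha$,
\begin{equation}\label{low}
a(\upsilon)=a'(\upsilon)\quad\text{and}\quad b(\upsilon,\xi)=b'(\upsilon,\xi).
\end{equation}
By symmetry, it suffices to show that $W\s W'$. Let $\tau\in W$.

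$\br$ If $\tau$ is low, then $\tau\in W'$ by \eqref{low}.

$\br$ Otherwise, let $\upsilon$ be the longest low initial segment of $\tau$, and fix
$k\in a(\tau)$. Then $\upsilon\in T(g_k)$. Putting $\xi:=e_{g_k}(\upsilon)$, we have
$k\in b(\upsilon,\xi)$ and $\tau\in T^{>i}(\upsilon,\xi)$. By \eqref{pattern}, the map $a$
is constant on $T^{>i}(\upsilon,\xi)$, so this whole set is contained in $W$.
Claim~\ref{tall} gives $\xi\le\alpha$. Now \eqref{low}, together with \eqref{pattern} for
both $W$ and $W'$, yields
$$a'(\tau)=b'(\upsilon,\xi)=b(\upsilon,\xi)=a(\tau)\in\mathcal S.$$
So $\tau\in W'$.
\end{proof}

By Fact~\ref{lcs}(1), each point of $I_\alpha(X)$ is the unique point of top rank in
some compact open set. So Claim~\ref{thin} shows that $|I_\alpha(X)|\le\lambda$ for all
$\alpha<\lambda^+$. The points of rank less than $\lambda^+$ form an open subspace of
$X$, and the topological sum of $\lambda$ copies of this subspace is
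$\lambda$-thin-tall.
\end{proof}

\begin{cor}\label{existence}
If $\lambda^{<\lambda}=\lambda$, or if $\lambda$ is a singular strong limit cardinal and
$\square_\lambda$ holds, then there is a $\lambda$-thin-tall space.
\end{cor}
\begin{proof}
Combine Corollary~\ref{getnarrow} with Theorem~\ref{construction}.
\end{proof}

\section{A model without thin-tall spaces}\label{model}

Until Corollary~\ref{equi}, $\lambda$ is a regular uncountable cardinal and
$\kappa>\lambda$ is inaccessible.

\subsection{Mitchell's forcing}

For $J\s\kappa$, let $\A_J$ be the poset of finite partial functions from
$J\times\omega$ to $2$. For $p\in\A_\kappa$, we write $p\restriction J$ for
$p\restriction(J\times\omega)$. A \emph{term} is a function $q$ such that:
\begin{itemize}
\item $\dom(q)$ is a set of fewer than $\lambda$ successor cardinals from
  $(\lambda,\kappa)$;
\item each $q(\alpha)$ is a nice $\A_\alpha$-name for a condition in $\Add(\lambda,1)$, as
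  computed in the extension by $\A_\alpha$.
\end{itemize}
The poset $\M$ consists of all pairs $(p,q)$ with $p\in\A_\kappa$ and $q$ a term. We let
$(p',q')\le(p,q)$ if $p'\supseteq p$, $\dom(q')\supseteq\dom(q)$, and
$p'\restriction\alpha\Vdash q'(\alpha)\le q(\alpha)$ for all $\alpha\in\dom(q)$. For
$\delta\le\kappa$, let $\M_\delta$ consist of the conditions whose coordinates all lie
below $\delta$.

Fix an $\M$-generic filter $G$ over $V$. Put $G_\delta:=G\cap\M_\delta$ and
$C_J:=\{p\in\A_J\mid(p,\emptyset)\in G\}$. We use the following standard properties;
see \cite{Mi,Ab,Un}.

\begin{fact}\label{mitchell}
\begin{enumerate}
\item $\M$ is $\kappa$-cc, preserves all cardinals $\le\lambda$, and forces
  $2^{\aleph_0}=\lambda^+=\kappa$. Also, $|\M_\delta|<\kappa$ for all $\delta<\kappa$.
\item For $\delta<\kappa$, the filter $G_\delta$ is $\M_\delta$-generic over $V$, and
  $C_{\kappa\setminus\delta}$ is $\A_{\kappa\setminus\delta}$-generic over $V[G_\delta]$.
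\item For $\delta\le\kappa$, every $\omega$-sequence of elements of $V$ that lies in
  $V[G_\delta]$ already lies in $V[C_\delta]$.
\end{enumerate}
\end{fact}

For the next two lemmas, fix $\delta\in(\lambda,\kappa)$ that is a limit cardinal in $V$.
Thus $\delta$ is in the domain of no term. We work in $V[G_\delta]$. Let $\Q$ be the
suborder of $\M$ consisting of the conditions whose restriction to $\delta$ is in
$G_\delta$. Then $G$ is $\Q$-generic over $V[G_\delta]$.

An \emph{upper term} is a term whose domain lies above $\delta$. An \emph{upper pair} is
a condition $(p,q)$ with $p\in\A_{\kappa\setminus\delta}$ and $q$ an upper term. Each
$r\in\Q$ is the greatest lower bound of its restriction to $\delta$ and an upper pair,
so $r$ and that pair belong to the same $\Q$-generic filters.

For upper terms, write $q'\le_*q$ if $(a,q')\le(a,q)$ for some $a\in C_\delta$. This is a
quasi-order. If $p'\supseteq p$ and $q'\le_*q$, then $(p',q')$ forces in $\Q$ that
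$(p,q)\in\dot G$, and hence forces everything that $(p,q)$ does.

\begin{lemma}\label{terms}
The following hold in $V[G_\delta]$.
\begin{enumerate}
\item Every $\le_*$-decreasing $\omega$-sequence of upper terms has a lower bound.
\item Let $(p_0,q),\ldots,(p_n,q)$ be upper pairs such that the conditions
  $p_k\restriction\{\delta\}$ are pairwise incompatible. Suppose that, for each $k\le n$,
  some extension of $(p_k,q)$ in $\Q$ forces a statement $\varphi_k$. Then there are
  $q'\le_*q$ and $p_k'\supseteq p_k$ in $\A_{\kappa\setminus\delta}$ such that
  $(p'_k,q')\Vdash_\Q\varphi_k$ for all $k\le n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Fact~\ref{mitchell}(3), the given sequence $\langle q_n\mid n<\omega\rangle$ has
an $\A_\delta$-name $\langle\dot q_n\mid n<\omega\rangle$. Let $a\in C_\delta$ force that
it is a $\le_*$-decreasing sequence of upper terms. Work in $V$. Below $a$, the names
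$\dot q_n$ have only countably many possible values. Let $d$ be the union of the
domains of these values, so that $|d|<\lambda$.

For $\alpha\in d$, let $q(\alpha)$ be an $\A_\alpha$-name for the following condition. If
$a$ is not in the generic filter, it is empty. Otherwise, it is the union of the
interpretations of $\dot q_n(\alpha)$, over those $n$ with $\alpha\in\dom(\dot q_n)$. This
is the union of a countable chain, so it is indeed a condition. If $a'\in C_\delta$
extends $a$ and forces $\dot q_n=q_n$, then $(a',q)\le(a',q_n)$. So $q\le_*q_n$ for all
$n$.

(2) For each $k$, choose $r_k=(a_k\cup p'_k,q_k)\le(p_k,q)$ in $\Q$ that forces
$\varphi_k$, where $a_k\in C_\delta$ and $p_k'\in\A_{\kappa\setminus\delta}$. Define a term
$q'$ with domain $\bigcup_{k\le n}\dom(q_k)\setminus\delta$ as follows. The name
$q'(\alpha)$ evaluates to $q_k(\alpha)$ if $\alpha\in\dom(q_k)$ and
$a_k\cup(p'_k\restriction\alpha)$ is in the generic filter. If there is no such $k$, it
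evaluates to $q(\alpha)$, or to $\emptyset$ in case $\alpha\notin\dom(q)$. Since
$\alpha>\delta$, the cases for different $k$ exclude one another.

Then $(\emptyset,q')\le(\emptyset,q)$. Also, $(a_k\cup p_k',q')$ extends the upper part of
$r_k$. As $a_k\in C_\delta$, it follows that $(p'_k,q')$ forces $r_k\in\dot G$.
\end{proof}

\subsection{Splitting}

The next lemma says that a subset of $\lambda$ either comes from a single Cohen real,
or splits all the old subsets of some old infinite set. Its use of one Cohen
coordinate to combine several extensions of a term goes back to Mitchell \cite{Mi}.

\begin{lemma}\label{split}
Let $U\in V[G]$ be a subset of $\lambda$. Suppose that every infinite $x\s\lambda$ in
$V[G_\delta]$ has an infinite subset in $V[G_\delta]$ that is not split by $U$. Then
$U\in V[G_\delta][C_J]$ for some countable $J\s\kappa\setminus\delta$ from $V$.
\end{lemma}
\begin{proof}
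By Fact~\ref{mitchell}(3), every countable set of ordinals in $V[G_\delta]$ is covered
by a countable set from $V$. So it suffices to find $J$ in $V[G_\delta]$. Suppose that
there is none. Work in $V[G_\delta]$, and fix a $\Q$-name $\dot U$ and an upper pair
$(p^*,q^*)$ that forces both the hypothesis and the nonexistence of $J$.

Say that a condition \emph{decides} $z<\lambda$ if it decides the statement
``$z\in\dot U$''. Call an upper pair $(p,q)$ \emph{rich} if, for every $q'\le_*q$ and
every finite set $P\s\A_{\kappa\setminus\delta}$ of extensions of $p$, there is
$z<\lambda$ that is decided by no $(p',q')$ with $p'\in P$.

\begin{claim}
There is a rich pair $(p,q)$ with $p\supseteq p^*$ and $q\le_*q^*$.
\end{claim}
\begin{proof}
Suppose not. Put $q_0:=q^*$. At stage $n<\omega$, we are given $q_n$ and some
$p_n\supseteq p^*$. Since $(p_n,q_n)$ is not rich, there are $q_{n+1}\le_*q_n$ and a finite
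set $P_n$ of extensions of $p_n$ such that every $z<\lambda$ is decided by
$(p',q_{n+1})$ for some $p'\in P_n$.

Let $J$ be the countable set of coordinates mentioned by $p^*$ or by a member of some
$P_n$. By the usual bookkeeping, we arrange that every extension of $p^*$ in $\A_J$
occurs as some $p_n$. By Lemma~\ref{terms}(1), let $q_\omega$ be a lower bound for the
terms $q_n$. For each $z<\lambda$, the set of $p'\in\A_J$ such that $(p',q_\omega)$ decides
$z$ is dense below $p^*$. So $(p^*,q_\omega)$ forces that $\dot U$ equals
$$\{z<\lambda\mid\text{for some }p'\in \dot C_J,\ (p',q_\omega)\Vdash z\in\dot U\}.$$
This set is computed in $V[G_\delta][\dot C_J]$, contrary to the choice of $(p^*,q^*)$.
\end{proof}

Fix $(p,q)$ as in the claim, and put $q_0:=q$. At stage $n<\omega$, we are given $q_n$ and
extensions $p_0,\ldots,p_n$ of $p$. Choose two extensions $p_k^0,p_k^1$ of each $p_k$ such
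that the restrictions to $\{\delta\}$ of these $2n+2$ conditions are pairwise
incompatible. By richness, some $z_n<\lambda$ is decided by none of the pairs
$(p_k^\epsilon,q_n)$. By Lemma~\ref{terms}(2), there are $q_{n+1}\le_*q_n$ and extensions
$p^0_{k,n},p^1_{k,n}$ of $p_k$, for $k\le n$, such that
$$(p^0_{k,n},q_{n+1})\Vdash z_n\notin\dot U\quad\text{and}\quad
(p^1_{k,n},q_{n+1})\Vdash z_n\in\dot U.$$
Let $J$ be the set of coordinates mentioned by the conditions $p^\epsilon_{k,n}$. Again
by bookkeeping, we arrange that $\langle p_k\mid k<\omega\rangle$ lists all extensions of
$p$ in $\A_J$. Let $q_\omega$ be a lower bound for the terms $q_n$.

For every infinite $Y\s\omega$ in $V[G_\delta]$ and every $\epsilon<2$, the set
$\{p^\epsilon_{k,n}\mid k\le n\in Y\}$ is dense below $p$ in $\A_J$. So $(p,q_\omega)$
forces that $\{z_n\mid n\in Y\}$ meets both $\dot U$ and its complement. In particular,
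the map $n\mapsto z_n$ is finite-to-one, so $x:=\{z_n\mid n<\omega\}$ is infinite. It also
follows that $(p,q_\omega)$ forces every infinite $y\s x$ from $V[G_\delta]$ to meet both
$\dot U$ and its complement. Applying this to the cofinite subsets of $y$, we see that
$\dot U$ is forced to split $y$. This contradicts the choice of $(p^*,q^*)$.
\end{proof}

\subsection{Scattered spaces in the extension}

We now apply Lemma~\ref{split} to the traces of compact open sets on the isolated
points. The last step of the proof is the familiar argument behind the weak
Freese--Nation property of Cohen extensions (cf.~\cite{FGS}).

\begin{thm}\label{nonexistence}
In $V[G]$, every LCS space with all levels of size at most $\lambda$ has size at most
$\lambda$.
\end{thm}
\begin{proof}
Work in $V[G]$, where $\kappa=\lambda^+$, and suppose that $X$ is a counterexample. Then
the height of $X$ is at least $\kappa$. We may assume that $I:=I_0(X)$ is a subset of
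$\lambda$. By a \emph{trace} we mean a set $K\cap I$, with $K\s X$ compact and open.

For $\gamma<\kappa$, let $\mathcal P_\gamma:=\mathcal P(\lambda)\cap V[G_\gamma]$. By
Fact~\ref{mitchell}(1) and the inaccessibility of $\kappa$ in $V$, each
$\mathcal P_\gamma$ has size at most $\lambda$, and
$\mathcal P(\lambda)=\bigcup_{\gamma<\kappa}\mathcal P_\gamma$. Passing to an open
subspace, we may assume that the height of $X$ is exactly $\kappa$. By Clauses (3)--(5)
of Fact~\ref{lcs}, there is then a function $f:\kappa\rightarrow\kappa$ such that, for all
$\gamma<\kappa$:
\begin{enumerate}
\item[(a)] the trace of every compact open set of rank at most $\gamma$ is in
  $\mathcal P_{f(\gamma)}$;
\item[(b)] every infinite $x\in\mathcal P_\gamma$ has an infinite subset in
  $\mathcal P_{f(\gamma)}$ that is split by no trace;
\item[(c)] if $A\in\mathcal P_\gamma$ is a subset of $I$ whose closure $\overline A$ in $X$
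  is compact, then all points of $\overline A$ have rank less than $f(\gamma)$.
\end{enumerate}
Fix $\delta<\eta$ in $(\lambda,\kappa)$ that are closed under $f$, are limit cardinals in
$V$, and have uncountable cofinality in $V[G]$. Let $K$ be a compact open set of rank
$\eta$, and put $U:=K\cap I$.

\begin{claim}
There are $\gamma<\eta$ and $J\s\kappa\setminus\eta$ from $V$ such that
$U\in V[G_\gamma][C_J]$.
\end{claim}
\begin{proof}
Every countably infinite $x\s\lambda$ in $V[G_\delta]$ lies in $V[C_\delta]$, by
Fact~\ref{mitchell}(3). As $\A_\delta$ is ccc and $\delta$ has uncountable cofinality,
$x\in\mathcal P_\beta$ for some $\beta<\delta$. So, by (b), $U$ satisfies the hypothesis of
Lemma~\ref{split} at $\delta$. That lemma gives a countable $J'\in V$ with
$U\in V[G_\delta][C_{J'}]$. Take $\gamma\in(\delta,\eta)$ above all elements of
$J'\cap\eta$, and put $J:=J'\setminus\eta$.
\end{proof}

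Fix $\gamma$ and $J$ as in the claim, and an $\A_J$-name $\dot U\in V[G_\gamma]$ for $U$.
For $p\in\A_J$, let
$$A_p:=\{z<\lambda\mid p\Vdash_{\A_J}z\in\dot U\}.$$
This set is in $\mathcal P_\gamma$. As forcing for atomic formulas is absolute, it is
computed in the same way in $V[G_\eta]$.

Since $f(\gamma)<\eta$, Fact~\ref{lcs} provides a point $t\in K$ of rank $f(\gamma)$ and a
compact open set $L$ of rank $f(\gamma)$ with $t\in L\s K$. By (a), $L\cap I\in V[G_\eta]$.
Now $L\cap I\s U$, and $C_J$ is generic over $V[G_\eta]$ by Fact~\ref{mitchell}(2). So some
$p\in C_J$ forces over $V[G_\eta]$ that $L\cap I\s\dot U$. For this $p$,
$$L\cap I\s A_p\s U\s K.$$
Thus $\overline{A_p}$ is compact, and $t\in L=\overline{L\cap I}\s\overline{A_p}$. As
$A_p\in\mathcal P_\gamma$ and $\rk(t)=f(\gamma)$, this contradicts (c).
\end{proof}

The lower bound in the next corollary can also be derived from \cite{KM}.

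\begin{cor}\label{equi}
The nonexistence of an $\omega_1$-thin-tall space is equiconsistent with the existence
of an inaccessible cardinal.
\end{cor}
\begin{proof}
One direction is Theorem~\ref{nonexistence} with $\lambda=\omega_1$. For the other,
suppose that $\omega_2$ is not inaccessible in $\mathrm L$. Then it is a successor
cardinal in $\mathrm L$, so there is $A\s\omega_1$ such that $\mathrm L[A]$ computes both
$\omega_1$ and $\omega_2$ correctly. As $\ch$ holds in $\mathrm L[A]$,
Corollary~\ref{getnarrow} gives a narrow subadditive coloring on $\omega_2$ there. It
remains narrow and subadditive in $V$. By Theorem~\ref{construction}, there is an
$\omega_1$-thin-tall space.
\end{proof}

\section{Concluding remarks}\label{remarks}

\begin{enumerate}
\item The levels of a scattered space are discrete. So, in the model of Theorem~B,
  every compact scattered Hausdorff space of size greater than $\lambda$ has a
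  discrete subspace of size greater than $\lambda$.
\item For singular $\lambda$, we used $\square_\lambda$ only to obtain the coloring of
  Fact~\ref{rho}. We do not know whether $\zfc$ proves that there is a
  $\beth_\omega$-thin-tall space.
\item Juh\'asz and Weiss \cite{JW} obtained LCS spaces of width $\omega$ and of every
  height below $\omega_2$. Our trees have size at most $\lambda$, so their ranks stay
  below $\lambda^+$. We do not know whether $\ch$ yields LCS spaces of width $\omega_1$
  and of every height below $\omega_3$.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Ab} U.~Abraham, \emph{Aronszajn trees on $\aleph_2$ and $\aleph_3$}, Ann. Pure
Appl. Logic \textbf{24} (1983), 213--230.

\bibitem{Ba} J.~Bagaria, \emph{Thin-tall spaces and cardinal sequences}, in: Open
Problems in Topology II (E.~Pearl, ed.), Elsevier, 2007, 115--124.

\bibitem{BS} J.~E.~Baumgartner and S.~Shelah, \emph{Remarks on superatomic Boolean
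algebras}, Ann. Pure Appl. Logic \textbf{33} (1987), 109--129.

\bibitem{BR} R.~Bonnet and M.~Rubin, \emph{On well-generated Boolean algebras}, Ann. Pure
Appl. Logic \textbf{105} (2000), 1--50.

\bibitem{FGS} S.~Fuchino, S.~Geschke and L.~Soukup, \emph{On the weak Freese--Nation
property of $\mathcal P(\omega)$}, Arch. Math. Logic \textbf{40} (2001), 425--435.

\bibitem{Hi} G.~Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London
Math. Soc. (3) \textbf{2} (1952), 326--336.

\bibitem{JSSS} I.~Juh\'asz, S.~Shelah, L.~Soukup and Z.~Szentmikl\'ossy, \emph{A tall space
with a small bottom}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1907--1916.

\bibitem{JW} I.~Juh\'asz and W.~Weiss, \emph{On thin-tall scattered spaces}, Colloq. Math.
\textbf{40} (1978), 63--68.

\bibitem{Ju} W.~Just, \emph{Two consistency results concerning thin-tall Boolean
algebras}, Algebra Universalis \textbf{20} (1985), 135--142.

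\bibitem{KM} P.~Koepke and J.~C.~Mart\'inez, \emph{Superatomic Boolean algebras
constructed from morasses}, J. Symbolic Logic \textbf{60} (1995), 940--951.

\bibitem{LHR} C.~Lambie-Hanson and A.~Rinot, \emph{Knaster and friends I: Closed colorings
and precalibers}, Algebra Universalis \textbf{79} (2018), Article 90.

\bibitem{LHR3} C.~Lambie-Hanson and A.~Rinot, \emph{Knaster and friends III: Subadditive
colorings}, J. Symbolic Logic \textbf{88} (2023), 1230--1280.

\bibitem{Ma} J.~C.~Mart\'inez, \emph{Some open questions for superatomic Boolean
algebras}, Notre Dame J. Formal Logic \textbf{46} (2005), 353--356.

\bibitem{Mi} W.~Mitchell, \emph{Aronszajn trees and the independence of the transfer
property}, Ann. Math. Logic \textbf{5} (1972), 21--46.

\bibitem{Ra} M.~Rajagopalan, \emph{A chain compact space which is not strongly scattered},
Israel J. Math. \textbf{23} (1976), 117--125.

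\bibitem{To} S.~Todorcevic, \emph{Walks on ordinals and their characteristics}, Progress
in Mathematics, vol.~263, Birkh\"auser, 2007.

\bibitem{Un} S.~Unger, \emph{Fragility and indestructibility II}, Ann. Pure Appl. Logic
\textbf{166} (2015), 1110--1122.

\end{thebibliography}
\end{document}
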